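\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,tikz}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\AA}{\mathcal{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\DIV}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\begin{document}

\title{Critical nuclei for magnetization reversal: needles and trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the barrier for reversing a uniformly magnetized crystal by a weak field $h$, for the full Landau--Lifshitz energy
\[
\EE_h[m]=\int_{\R^3}|\nabla m|^2+\phi(m)+|H|^2-2h(1+m_1)\,dx,\qquad |m|=1.
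\]
Here $\phi$ is the anisotropy and $H$ is the stray field. For every field below the anisotropy field, the barrier is attained by a critical nucleus. As $h\to0$, the barrier is of order $h^{-5/2}|\ln h|^{1/2}$ if the crystal has one easy axis, and of order $h^{-5/2}$ if it has several. For the standard uniaxial anisotropy we give a three-term expansion and show that the rescaled nucleus converges to a straight cycloid of revolution. With several easy axes, needles are not optimal, and the nucleus concentrates on an infinitely ramified system of curves.
\end{abstract}

\maketitle

\section{Introduction}

A ferromagnet which is uniformly magnetized against a weak applied field is metastable. It reverses only after a domain of the favoured phase has grown beyond a critical size. The energy needed to get there is the \emph{nucleation barrier}, and the configuration at the top of the barrier is the \emph{critical nucleus}. Since the work of D\"oring \cite{Dor}, both have been estimated by assuming that the nucleus is a prolate ellipsoid with a sharp wall; see \cite{HS,Pri}, and \cite{Lan} for ferroelectrics. In this paper we study them for the three-dimensional Landau--Lifshitz energy, without any ansatz.

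The magnetization $m:\R^3\to S^2$ tends to $-e_1$ at infinity, and the applied field is $he_1$ with $h>0$. Throughout we write
\[
v:=m+e_1,\qquad w:=\tfrac12(1+m_1)=\tfrac14|v|^2\in[0,1].
\]
The stray field $H=H[v]\in L^2$ solves $\operatorname{curl}H=0$ and $\DIV(v+H)=0$. The internal energy, the reversed volume and the total energy are
\begin{equation}\label{energy}
\EE[m]:=\int_{\R^3}|\nabla m|^2+\phi(m)+|H|^2\,dx,\qquad V[m]:=\int_{\R^3}w\,dx,\qquad \EE_h:=\EE-4hV.
\end{equation}
The basic examples are $\phi=Q(1-m_1^2)$ for uniaxial crystals such as cobalt, and $\phi=Q\sum_{i<j}m_i^2m_j^2$ for cubic crystals such as iron.

Up to constants, a needle of radius $R$ and length $L$ has energy $RL+R^4L^{-1}\ln(L/R)-hR^2L$. The saddle point of this expression predicts a barrier of order $h^{-5/2}|\ln h|^{1/2}$. Rigorous results have concerned a sharp interface model with $m=\pm e_1$ and prescribed volume. For that model, Kn\"upfer and Nolte \cite{KN} proved the existence of minimizers and found the scaling of their energy. Kn\"upfer and Stantejsky \cite{KS} obtained a $\Gamma$-limit for the cross-sectional area, assuming that the rescaled domains stay in a fixed ball.

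We show that the predicted order is correct for \eqref{energy} if and only if the crystal has a single easy axis (Theorem \ref{thm-scaling}). A critical nucleus always exists (Theorem \ref{thm-exist}). In the standard uniaxial case we expand the barrier to three terms and identify the limit of the nucleus as a set (Theorem \ref{thm-needle}). A second easy axis allows magnetic flux to turn corners without creating charges. The nucleus can then branch and spread its charge, and this removes the logarithm (Theorem \ref{thm-tree}).

\begin{remark}[Relation to physical units]
Let $M_s$ be the saturation magnetization. In \eqref{energy}, lengths are measured in units of the exchange length, fields in units of $M_s$, and energy densities in units of $\frac12\mu_0M_s^2$. Thus $Q$ is the quality factor \cite{HS}. It is arbitrary and stays fixed as $h\to0$.
\end{remark}

\begin{remark}[Relation to the sharp interface model]
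For finite $Q$ the magnetization tilts in the stray field, so that a uniaxial crystal has the transverse permeability $\mu=1+1/Q$ \cite{WBS,KM}. This effect is absent when $m=\pm e_1$. It changes the barrier at leading order, by the factor $\mu^{-1/2}$.
\end{remark}

\textbf{Notation.} The relations $\lesssim$, $\gtrsim$, $\sim$ and the constants $c,C$ may depend on $\phi$ and on the constants in the hypotheses. Except in Section \ref{sec-exist}, they do not depend on $h$. We split vectors as $x=(x_1,x')$ and $m=(m_1,m')$. The perimeter of $\Omega$ in $Y$ is $\PP(\Omega;Y)$, and $\|\cdot\|_{L^p}$ refers to the whole space. The Fourier transform is unitary, so that $\int|H|^2=\int|\xi\cdot\hat v|^2|\xi|^{-2}d\xi$.

\section{Setting and statement of results}

\textbf{Setting and rescaled variables.} We assume that $\phi\in C^2(S^2)$ is even and nonnegative, that $\phi(\pm e_1)=0$, and that the anisotropy field
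\[
h_c:=\liminf_{m\to-e_1}\frac{\phi(m)}{|m+e_1|^2}
\]
is positive. We call $\phi$ \emph{uniaxial} if it has no other zeros, and \emph{multiaxial} otherwise. The admissible class is $\AA:=\{m:\R^3\to S^2 : m+e_1\in H^1\}$. A \emph{reversal path} is a curve $m:[0,\infty)\to\AA$ which is continuous in $L^2$, with $m(0)=-e_1$ and $V[m(t)]\to\infty$ as $t\to\infty$. The barrier is
\[
\BB(h):=\inf_{\text{reversal paths}}\ \sup_{t\ge0}\ \EE_h[m(t)].
\]

For $\phi=Q(1-m_1^2)$ and small $h$, let $\eps$ be the small solution of $2\eps^2|\ln\eps|=h$, and set
\begin{equation}\label{scales}
\Lambda:=|\ln\eps|,\qquad\gamma:=4\sqrt Q,\qquad\mu:=1+\frac1Q,\qquad R:=\frac{\gamma}{2h},\qquad L:=\frac{R}{\eps\sqrt\mu}.
\end{equation}
Here $\gamma$ is the wall energy per unit area. We use the variables $(t,y)=(x_1/L,x'/R)$. The limit shape is generated by the cycloid
\[
t=\tfrac12(\alpha+\sin\alpha),\qquad\rho(t)=\tfrac12(1+\cos\alpha),\qquad|\alpha|\le\pi,
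\]
with $\rho=0$ for $|t|\ge\frac\pi2$. Let $\chi_0$ be the characteristic function of $\{|y|<\rho(t)\}$ and let $a_0:=\pi\rho^2$. On the arch, $dt=\rho\,d\alpha$ and $\rho\rho'^2=1-\rho$. This gives
\begin{equation}\label{values}
V_0:=\int a_0=\frac{5\pi^2}8,\qquad P_0:=\int2\sqrt{\pi a_0}=\frac{3\pi^2}2,\qquad A:=\int a_0'^2=\frac{\pi^3}2.
\end{equation}
With Euler's constant $\gamma_E$, we define the universal number
\begin{equation}\label{cstar}
c_*:=\frac1A\Big(\int a_0'^2\ln\frac{4\pi}{a_0}\,dt-\int|\widehat{a_0'}(\tau)|^2\ln\tau^2\,d\tau\Big)-2\gamma_E .
\end{equation}

\textbf{Main results.} Our first result holds for all fields at which the uniform state is linearly stable.

\begin{theorem}[Critical nucleus]\label{thm-exist}
Let $0<h<h_c$. Then $0<\BB(h)<\infty$, and there is $m_h\in\AA$ with
\begin{equation}\label{dilation}
\EE_h[m_h(\cdot/s)]=\tfrac12(3s-s^3)\,\BB(h)\qquad\text{for all }s>0.
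\end{equation}
Every such $m_h$ is a weak solution of $m\times(\Delta m-\frac12\nabla\phi(m)+H+he_1)=0$.
\end{theorem}

Thus the dilations of $m_h$ form an optimal reversal path whose highest point is $m_h$. We call any such $m_h$ a critical nucleus.

\begin{theorem}[Scaling of the barrier]\label{thm-scaling}
For small $h$,
\[
\BB(h)\sim\begin{cases}h^{-5/2}|\ln h|^{1/2}&\text{if $\phi$ is uniaxial,}\\ h^{-5/2}&\text{if $\phi$ is multiaxial.}\end{cases}
\]
\end{theorem}

In particular, for cubic crystals the needle ansatz overestimates the barrier by an unbounded factor. The next two theorems describe the two cases in more detail.

\begin{theorem}[Needles]\label{thm-needle}
Let $\phi=Q(1-m_1^2)$ with $Q>0$, and let $h\to0$.
\begin{enumerate}
\item The barrier satisfies
\[
\BB(h)=\frac{8\pi^2Q^2}{\sqrt{1+Q}}\;h^{-5/2}\Big(\ln\frac1h+\ln\ln\frac1h+c_*+o(1)\Big)^{1/2}.
\]
\item Let $m_h$ be critical nuclei, or any elements of $\AA$ with
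\begin{equation}\label{almost}
V[m_h]=V_0R^2L,\qquad\EE_h[m_h]\le\big(1+o(|\ln h|^{-1})\big)\BB(h).
\end{equation}
Then, after translations, $w_h(Lt,Ry)\to\chi_0(t,y)$ in $L^1(\R^3)$.
\end{enumerate}
\end{theorem}

Every reversal path crosses the volume $V_0R^2L$. Hence every path which is optimal to the accuracy \eqref{almost} passes through an asymptotically cycloidal needle. Part (2) also covers minimizers of $\EE$ at large prescribed volume. Bending the needle by a distance of order $R$ changes its energy only by the relative amount $|\ln h|^{-1}$. This is why the straightness of the axis requires the third term of the expansion.

\begin{theorem}[Trees]\label{thm-tree}
Let $\phi$ be multiaxial and let $h\to0$. Let $m_h$ be critical nuclei, or any elements of $\AA$ with $V[m_h]\sim h^{-7/2}$ and $\EE[m_h]\lesssim h^{-5/2}$. After translations and along a subsequence,
\[
h^{-1}v_h(h^{-3/2}\,\cdot)\to T+p\qquad\text{in distributions,}
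\]
where $p\in L^2$ and $T$ is a finite vector measure with the following properties.
\begin{enumerate}
\item $T=\theta\,\HH^1\llcorner\Gamma\neq0$, where $\Gamma$ is countably rectifiable, $\theta$ is tangent to $\Gamma$, and $|\theta|\lesssim\theta_1$.
\item The charge $\DIV T$ is a nonzero element of $\dot H^{-1}$. Its support has non-$\sigma$-finite length in every open set which it meets.
\end{enumerate}
\end{theorem}

So the flux runs along countably many curves, but no closed countable union of rectifiable curves carries it. In particular, the limit is not a finite collection of needles, nor a tree with finitely many branches.

\textbf{Comparison to previous results.} The closest works are \cite{KN,KS} and the paper \cite{KM} of Kn\"upfer and Muratov on uniaxial plates near saturation. In \cite{KM} the permeability $\mu$ is justified under an assumption on the tilt of $m$ away from the walls. A one-dimensional needle energy of the type $\int\sqrt a+a'^2$ is also derived there formally, and its Euler--Lagrange equation is solved. We take the separation of walls from domains in Lemma \ref{lem-reduce} from that paper.

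The same one-dimensional energy is the $\Gamma$-limit in \cite{KS}. Compared with that result, Theorem \ref{thm-needle} treats the full model, needs no confinement, and goes beyond leading order. It also gives convergence of the domains and not only of their cross-sectional areas. This proves an asymptotic form of the rotational symmetry which is expected in \cite{KS}. Our profile differs from the one in Theorem 2.4(2) of the arXiv version of \cite{KS}. By Lemma \ref{lem-1d}, the integration constant called $\alpha_0$ there has to vanish. Indeed, with the parameters stated there the gradient term alone exceeds $11$, while the optimally scaled cycloid has energy below $3.6$ in the same normalization.

Micromagnetic saddle points have been studied in reduced geometries such as wires \cite{Bra} and spheres \cite{GMM}. For Theorem \ref{thm-exist} we adapt the constrained minimization of Coleman, Glaser and Martin \cite{CGM} and Brezis and Lieb \cite{BL} to sphere-valued maps. In elasticity it is known that additional wells can lower the energy of an inclusion \cite{KK,KKO,RT}. Our tree is modelled on the branching of flux tubes in type-I superconductors \cite{CCKO,CGOS}. Estimating the flux through a slice by a test function is also a standard device in that context and in \cite{KM}. We are not aware of earlier ansatz-free results on $\BB(h)$.

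\textbf{What remains open.} We do not prove exact rotational symmetry for fixed $h>0$. In the multiaxial case we determine neither the leading constant nor the dimension of the support of $\DIV T$. The model describes an infinite perfect crystal without magnetostriction.

\section{Proofs}

\subsection{Preliminaries}

The constraint $|m|=1$ is restored by a device of Hardt, Kinderlehrer and Lin \cite{HKL}.

\begin{lemma}[Projection]\label{lem-proj}
Let $u+e_1\in H^1(\R^3,\R^3)$ with $|u|\le1$, and let $Z:=\{|u|<1\}$ be bounded. Then there is $m\in\AA$ with $m=u$ outside $Z$ and $\int_Z|\nabla m|^2\lesssim\int_Z|\nabla u|^2$.
\end{lemma}

\begin{proof}
For $|z|<\frac12$ let $\Pi_z(u)$ be the point where the ray from $z$ through $u$ meets $S^2$. Then $|\nabla(\Pi_z\circ u)|\lesssim|\nabla u|/|u-z|$. Since $\int_{|z|<1/2}|u-z|^{-2}dz\lesssim1$, we can take $m=\Pi_z\circ u$ for a suitable $z$.
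\end{proof}

The cycloid enters through the following inequality. Let $W_\lambda(b):=2\sqrt{\pi b}-\lambda b$.

\begin{lemma}[One-dimensional barrier]\label{lem-1d}
Let $0\le b\in H^1(\R)$ with $\max b=4\pi/\lambda^2$, where $\lambda>0$, and let $\eta\ge0$. Then
\[
\int_{\{b>\eta\}}W_\lambda(b)\,dt+\frac1{2\pi}\int_\R b'^2\,dt\ \ge\ \frac{\pi^2}2\Big(\frac2\lambda\Big)^{5/2}-C\eta^{5/4}.
\]
If equality holds with $\lambda=2$ and $\eta=0$, and if $\int b\le V_0$, then $b$ is a translate of $a_0$.
\end{lemma}

\begin{proof}
We have $W_\lambda(b)\ge0$ and $W_\lambda(b)+b'^2/2\pi\ge\sqrt{2W_\lambda(b)/\pi}\,|b'|$. The function $b$ runs through $(0,\max b)$ at least twice, and
\[
2\int_0^{\max b}\sqrt{2W_\lambda(b)/\pi}\,db=8\pi\Big(\frac2\lambda\Big)^{5/2}\int_0^1r^{3/2}(1-r)^{1/2}dr=\frac{\pi^2}2\Big(\frac2\lambda\Big)^{5/2}.
\]
The range $b\le\eta$ contributes at most $C\eta^{5/4}$. In the case of equality, $b$ is monotone on either side of a maximum point and solves $b'^2=2\pi W_2(b)$, as $a_0$ does. So $b$ is a translate of $a_0$, possibly with an inserted interval on which $b=\pi$. The condition $\int b\le V_0$ excludes such an interval.
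\end{proof}

We set $F_0:=P_0+A/2\pi=7\pi^2/4$ and note that
\begin{equation}\label{legendre}
\lambda V_0+\frac{\pi^2}2\Big(\frac2\lambda\Big)^{5/2}\ge F_0,\qquad\text{with equality only for }\lambda=2.
\end{equation}

\subsection{Proof of Theorem \ref{thm-exist}}\label{sec-exist}

We write $\EE_h=D-U$, where
\[
D[m]:=\int|\nabla m|^2,\qquad U[m]:=\int h|v|^2-\phi(m)-|H|^2 .
\]
Then $\EE_h[m(\cdot/s)]=sD[m]-s^3U[m]$, and $U$ is continuous in $L^2$. Since $h<h_c$, we have $h|v|^2-\phi(m)\le-c|v|^2+C|v|^6$. By the Sobolev inequality,
\begin{equation}\label{coercive}
U[m]+c\|v\|_{L^2}^2\le C\|v\|_{L^6}^6\le CD[m]^3 .
\end{equation}
For $v=2e_1\one_{B_1}(x_1/\ell,x')$ we have $\int|H|^2=o(\ell)$ as $\ell\to\infty$, and hence $U>0$. Smoothing the angle of $m$ gives an element of $\AA$ with $U>0$. Therefore
\[
S:=\inf\{D[m]\,U[m]^{-1/3}:m\in\AA,\ U[m]>0\}\in(0,\infty).
\]

\emph{The value of the barrier.} If $U[m]>0$, the dilations of $m$ form a reversal path. This gives
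\begin{equation}\label{upperB}
\BB(h)\le2\,(D[m]/3)^{3/2}\,U[m]^{-1/2},
\end{equation}
so $\BB(h)\le2U_*$ with $U_*:=(S/3)^{3/2}$. Conversely, consider a reversal path on which $\EE_h$ is bounded above. If $U<U_*$ along the whole path, then $D$ and $-U$ are bounded above. By \eqref{coercive}, $V$ is then bounded, which is impossible. So $U=U_*$ at some time, and there $\EE_h\ge SU_*^{1/3}-U_*=2U_*$. Hence $\BB(h)=2U_*$.

\emph{The infimum $S$ is attained.} Let $U[m_j]=1$ and $D[m_j]\to S$. By \eqref{coercive} and $|v_j|\le2$, the sequence $v_j$ is bounded in $H^1$ and $\|v_j\|_{L^4}\ge c$. By \cite[Lemma I.1]{Lio} we may translate and pass to a subsequence so that $v_j\rightharpoonup v\ne0$ in $H^1$. Then $m:=v-e_1\in\AA$.

Choose integers $k_j\to\infty$ with $\|v_j-v\|_{L^2(B_{2k_j})}\to0$. On one of the shells $B_{r_j+1}\setminus B_{r_j}$ with $k_j\le r_j<2k_j$, the integral of $|\nabla v_j|^2+|v_j|^2$ is $O(1/k_j)$. We cut off $v_j$ across this shell and apply Lemma \ref{lem-proj}. This gives $\tilde m_j\in\AA$ which equals $-e_1$ in $B_{r_j}$ and $m_j$ outside $B_{r_j+1}$. On the shell, $\nabla\tilde v_j\to0$ in $L^2$, and so does $\tilde v_j$ by the Poincar\'e inequality. Thus $v_j-v-\tilde v_j\to0$ and $\tilde v_j\rightharpoonup0$ in $L^2$. The local part of $U$ splits into its integrals over $B_{r_j}$ and the complement, and the stray field energy is a bounded quadratic form. Therefore
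\[
U[\tilde m_j]\to1-U[m],\qquad\limsup D[\tilde m_j]\le S-D[m].
\]
It follows that $S\ge D[m]+S(1-U[m])_+^{1/3}$. Since $D[m]>0$, we must have $U[m]>0$. Then $D[m]\ge SU[m]^{1/3}$, and strict concavity of the cube root excludes $U[m]<1$. So $U[m]\ge1$ and $D[m]\le S$, and $m$ attains $S$.

We dilate $m$ so that $U=U_*$. Then $D=3U_*$, which is \eqref{dilation}. Conversely, any $m_h$ satisfying \eqref{dilation} minimizes $D-SU^{1/3}$ on $\{U>0\}$, and $\frac S3U[m_h]^{-2/3}=1$. So the first variation of $D-U$ vanishes at $m_h$. \qed

\subsection{Proof of Theorem \ref{thm-scaling}}

A uniaxial $\phi$ lies between two positive multiples of $1-m_1^2$, and $\BB$ is monotone in $\phi$. The uniaxial case therefore follows from Theorem \ref{thm-needle}, which is proved independently in Section \ref{sec-needle}. For the multiaxial case we start with the lower bound.

Let $m\in\AA$. Fix a small $w_0>0$ such that $\phi(m)\gtrsim|v|^2$ where $w\le2w_0$. On $\{w_0<w<2w_0\}$ we have $|\nabla w|\lesssim|\nabla m|^2+\phi(m)$. By the coarea formula there is a level $w_1\in(w_0,2w_0)$ such that
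\[
\Omega:=\{w>w_1\},\qquad f:=v\one_\Omega,\qquad g:=H+v\one_{\R^3\setminus\Omega}
\]
satisfy
\begin{equation}\label{fg}
\PP(\Omega)+\|g\|_{L^2}^2\lesssim\EE[m],\qquad\DIV(f+g)=0,\qquad w_0|\Omega|\le V[m]\le|\Omega|+C\EE[m].
\end{equation}
In this subsection $R$ is a large parameter and $L:=R^{3/2}$. We introduce the measures
\[
\alpha(Y):=\frac{|\Omega\cap LY|}{R^2L},\qquad\nu(Y):=\frac1{RL}\Big(\PP(\Omega;LY)+\int_{LY}|g|^2\Big).
\]
For a cube $Y$, let $Y^*$ be the concentric cube with three times the side length.

\begin{lemma}[Local lower bound]\label{lem-local}
Let $\EE[m]\lesssim RL$ and let $Y$ be an open coordinate cube of side $l$. Then
\[
\alpha(Y)\lesssim\Big(\sqrt\beta+\frac{l^2}\beta\Big)\nu(Y^*)\qquad\text{whenever}\quad\frac{\alpha(Y^*)}l+\sqrt l\le\beta\le c\,l^2R .
\]
\end{lemma}

\begin{proof}
Let $\zeta$ be a cutoff function for $LY$ in $LY^*$ with $|\nabla\zeta|\lesssim(lL)^{-1}$. For a.e.\ $z\in\R$,
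\[
\int_{\{x_1=z\}}(f_1+g_1)\zeta=\int_{\{x_1<z\}}(f+g)\cdot\nabla\zeta\lesssim\frac{|\Omega\cap LY^*|}{lL}+\sqrt{lL}\,\|g\|_{L^2}\lesssim R^2\beta .
\]
Let $a(z)$ be the area of the slice of $\Omega\cap LY$ at $x_1=z$, and let $G(z)$ be the integral of $|g|^2$ over the slice of $LY^*$. Since $f_1\ge2w_0\one_\Omega$, we get
\[
a(z)\le C_1R^2\beta+C_1lL\sqrt{G(z)}.
\]
If $a(z)\le2C_1R^2\beta$, then for small $c$ the slice fills at most half of its square. By the relative isoperimetric inequality, $a(z)$ is at most $CR\sqrt\beta$ times the relative perimeter of the slice. Otherwise $a(z)\le2C_1lL\sqrt{G(z)}$, and so $a(z)\lesssim a(z)^2/(R^2\beta)\lesssim Rl^2G(z)/\beta$. We integrate in $z$ and divide by $R^2L$.
\end{proof}

Suppose that $V[m]=R^2L$ and $\EE[m]\le RL$. Then $\alpha(\R^3)\sim1$ by \eqref{fg}. We apply the lemma with $l=1$ and a large constant $\beta$, and sum over a tiling. This gives $\nu(\R^3)\gtrsim1$. Hence $\EE[m]\gtrsim V[m]^{5/7}$ whenever $V[m]$ is large. For a small $c_1>0$ we conclude that
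\begin{equation}\label{lowerB}
\EE_h[m]\gtrsim h^{-5/2}\qquad\text{if }V[m]=c_1h^{-7/2}.
\end{equation}
Every reversal path crosses this volume, so $\BB(h)\gtrsim h^{-5/2}$.

\begin{proposition}[Branched construction]\label{prp-tree}
Let $\phi$ be multiaxial. Let $R=4^N$ and $L=8^N$ with a large integer $N$. Then there is $m\in\AA$ with $\EE[m]\lesssim RL$ and $V[m]\gtrsim R^2L$.
\end{proposition}

\begin{proof}
Let $e_*\ne\pm e_1$ be a zero of $\phi$. The vectors $v_\pm:=e_1\pm e_*$ are orthogonal and have positive first components. The four wells $-e_1,e_*,-e_*,e_1$ correspond to $v=0,v_+,v_-,v_++v_-$. Thus tubes in the directions $v_+$ and $v_-$ may cross without leaving the wells. We identify the plane spanned by $v_\pm$ with $\R^2$ by means of this basis, and let $e_\perp$ be its unit normal. We call $X_1+X_2$ the \emph{time} of the point $X_1v_++X_2v_-+X_3e_\perp$.

\emph{The skeleton.} In the unit square consider the four polygonal lines
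\begin{align*}
&0\to(0,\tfrac19)\to(\tfrac19,\tfrac19),&&0\to(0,\tfrac59)\to(\tfrac19,\tfrac59),\\
&0\to(\tfrac59,0)\to(\tfrac59,\tfrac19),&&0\to(0,\tfrac12)\to(\tfrac59,\tfrac12)\to(\tfrac59,\tfrac59).
\end{align*}
To the endpoint $z$ of each line we attach the square $z+[0,\frac13]^2$; see Figure \ref{fig}. Any two of the four resulting sets meet only in an initial segment, possibly a point, which the two lines leave in different directions. We start from $[0,L]^2$ and repeat this pattern in each attached square, for $N$ generations. This yields $4^N$ lines $c_i$, indexed by words $i$ of length $N$ in four letters. Parametrized by time, they have velocity $v_+$ or $v_-$.

\begin{figure}[ht]
\begin{tikzpicture}[scale=0.4]
\draw[dotted] (0,0) rectangle (9,9);
\foreach \x in {1,5} \foreach \y in {1,5} \fill[gray!30] (\x,\y) rectangle ++(3,3);
\draw[thick] (0,0)--(0,5)--(1,5) (0,1)--(1,1) (0,0)--(5,0)--(5,1) (0,4.5)--(5,4.5)--(5,5);
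\end{tikzpicture}
\caption{One generation of the tree. The pattern is repeated in the shaded squares.}\label{fig}
\end{figure}

\emph{The tubes.} Subdivide $\Sigma:=[-\frac R2,\frac R2]^2$ dyadically $N$ times. This assigns a word $i(\sigma)$ to a.e.\ $\sigma\in\Sigma$. Put
\[
\Phi_\sigma(t):=c_{i(\sigma)}(t)+\sigma_1(v_+-v_-)+\sigma_2e_\perp .
\]
The map $(t,\sigma)\mapsto\Phi_\sigma(t)$ has the constant Jacobian $J=|v_+||v_-|$. We claim that it is injective on each of the two sets where $\dot\Phi=v_+$ and $\dot\Phi=v_-$.

Let $\Phi_\sigma(t)=\Phi_{\sigma'}(t')$ with equal velocities, and let $i,i'$ be the two words. Comparing times gives $t=t'$. If $c_i(t)=c_{i'}(t)$, then $\sigma=\sigma'$. Otherwise the words agree in exactly $j<N$ initial letters, and $t$ comes after the branching of $c_i$ and $c_{i'}$. The velocities agree, so at least one of the two points has left the segment issuing from the branch point. Hence $|c_i(t)-c_{i'}(t)|\gtrsim3^{-j}L$. But $|\sigma-\sigma'|\lesssim2^{-j}R\le(3/4)^N3^{-j}L$. For large $N$ this is a contradiction, and the claim follows.

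Let $\Omega_\pm$ be the images of the two sets, and let $f:=v_+\one_{\Omega_+}+v_-\one_{\Omega_-}$. If $z(\sigma)$ denotes the endpoint of $\Phi_\sigma$, then
\[
\int f\cdot\nabla\psi\,dx=J\int_\Sigma\psi(z(\sigma))-\psi(\Phi_\sigma(0))\,d\sigma\qquad\text{for }\psi\in C_c^\infty .
\]
So far $f$ is supported at nonnegative times. We extend $f$ and $\Omega_\pm$ by $f(-x)=f(x)$. Since $\Sigma=-\Sigma$, the charges at time zero cancel.

\emph{The energy.} The remaining charges sit at the points $\pm z(\sigma)$. If $i(\sigma)=i(\sigma')$, then $|z(\sigma)-z(\sigma')|\sim|\sigma-\sigma'|$. If the words agree in exactly $j<N$ initial letters, then $|z(\sigma)-z(\sigma')|\gtrsim3^{-j}L$. Therefore
\[
\int|H[f]|^2\lesssim\int_\Sigma\int_\Sigma\frac{d\sigma\,d\sigma'}{|z(\sigma)-z(\sigma')|}\lesssim4^N(2^{-N}R)^3+\sum_{j<N}\frac{4^{-j}R^4}{3^{-j}L}\lesssim RL .
\]
Generation $j$ consists of $O(4^j)$ parallelepipeds of width $O(2^{-j}R)$ and length $O(3^{-j}L)$. So $\PP(\Omega_\pm)\lesssim\sum_j(2/3)^jRL\lesssim RL$. Every line has length $\gtrsim L$, and so $\int f_1\gtrsim R^2L$.

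Finally let $\Psi:[0,1]^2\to S^2$ be Lipschitz with $\Psi(k,l)=-e_1+kv_++lv_-$ for $k,l\in\{0,1\}$. The four wells lie on a great circle, so $\Psi$ is obtained by interpolating the angle. With a mollifier $\zeta$ at scale one, set $m:=\Psi(\zeta*\one_{\Omega_+},\zeta*\one_{\Omega_-})$. Then
\[
\|\nabla m\|_{L^2}^2+\|v-f\|_{L^1}\lesssim\PP(\Omega_+)+\PP(\Omega_-)\lesssim RL.
\]
Since $\phi(m)+|v-f|^2\lesssim|v-f|$ and $H$ is bounded on $L^2$, the assertion follows.
\end{proof}

Choose $N$ such that $C_2\le hR<4C_2$ for a large constant $C_2$. Then $4hV[m]\ge2\EE[m]$, so $U[m]\ge D[m]$. By \eqref{upperB}, $\BB(h)\le D[m]\lesssim h^{-5/2}$. \qed

\subsection{Proof of Theorem \ref{thm-needle}}\label{sec-needle}

We return to the scales \eqref{scales} and put $\kappa:=\eps^{1/8}$. Note that
\begin{equation}\label{relations}
4hR=2\gamma,\qquad4\eps^2R=\gamma/\Lambda,\qquad L/R^2\sim\kappa^8\Lambda .
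\end{equation}
The idea is to write the stray field energy as an integral over transverse length scales. Each intermediate scale obeys the sharp one-dimensional inequality, with errors that can be summed over the scales. The two ends of the range of scales produce $c_*$.

Let $(\tau,k)$ be dual to $(t,y)$, and let $\Xi^2:=\eps^2\tau^2+|k|^2$. For functions or measures on $\R^2$ and $s>0$ we use the Hilbert norm
\[
\|u\|_s^2:=\iint e^{-|y-z|^2/4s}u(y)u(z)\,dy\,dz=4\pi s\int e^{-s|k|^2}|\hat u|^2dk .
\]
Let $g_\delta*$ denote convolution in $t$ with the Gaussian of variance $\delta^2$. For $u=u(t,y)$ and $\eps\ge0$ put
\[
n_\eps[u](s):=4\pi s\int\tau^2e^{-s\Xi^2}|\hat u|^2\,d\tau\,dk=\int\|\partial_t(g_{\eps\sqrt s}*u)(t)\|_s^2\,dt .
\]
With $\xi=(\tau/L,k/R)$ we have $M(\xi):=\xi_1^2+\mu|\xi'|^2=\mu\Xi^2/R^2$. Let $u^\sharp(x):=u(x_1/L,x'/R)$. By \eqref{relations}, for $s_0\ge0$,
\begin{equation}\label{scaledec}
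\int\frac{4\xi_1^2}Me^{-s_0\Xi^2}|\widehat{u^\sharp}|^2d\xi=\frac{\gamma RL}{4\pi\Lambda}\int_{s_0}^\infty n_\eps[u](s)\frac{ds}s .
\end{equation}
The reduced energy is
\[
F_\eps[\chi]:=P[\chi]+\frac1{4\pi\Lambda}\int_{\kappa^2}^\infty n_\eps[\chi](s)\frac{ds}s,\qquad P[\chi]:=\int|\nabla_y\chi| .
\]
We use it for $\chi\in BV(\R^3,\{0,1\})$ with
\begin{equation}\label{class}
\int\chi=V_0+O(\kappa),\qquad\int|(\eps\partial_t\chi,\nabla_y\chi)|\lesssim1 .
\end{equation}

\begin{lemma}[Reduction to sets]\label{lem-reduce}
Let $m\in\AA$ with $V[m]=V_0R^2L$ and $\EE[m]\lesssim RL$. Then there is $\chi$ satisfying \eqref{class} with
\[
\|\chi-w(L\cdot,R\cdot)\|_{L^1}\lesssim\kappa,\qquad\EE[m]\ge\gamma RL\,(F_\eps[\chi]-C\kappa).
\]
\end{lemma}

\begin{proof}
We have $\phi(m)=Q|m'|^2=4Qw(1-w)$. So the wall region $Z:=\{\kappa<w<1-\kappa\}$ has volume $\lesssim RL/\kappa$. Since $|m'||\nabla m|\ge|\nabla m_1|$, we also have $|\nabla m|^2+Q|m'|^2\ge\gamma|\nabla w|$. By the coarea formula, some superlevel set $\Omega$ of $w$, with level in $(\kappa,1-\kappa)$, satisfies
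\[
(1-2\kappa)\gamma\,\PP(\Omega)\le\int_Z|\nabla m|^2+Q|m'|^2 .
\]
Define $\chi$ by $\chi^\sharp=\one_\Omega$. Then $\PP(\Omega)\ge RL\int|(\eps\partial_t\chi,\nabla_y\chi)|$.

We decompose $v=2\one_\Omega e_1+p+q$ with $p:=(0,m')\one_{\R^3\setminus Z}$. Then $|q|\lesssim1$ on $Z$ and $|q|\le|m'|^2$ elsewhere, so $\|q\|_{L^1}\lesssim RL/\kappa$. Since $q_1=2(w-\one_\Omega)$ and $\kappa^2R\ge1$, this proves the $L^1$ estimate and \eqref{class}. As $M=|\xi|^2+|\xi'|^2/Q$, the Cauchy--Schwarz inequality gives
\[
\frac{|\xi\cdot\hat v|^2}{|\xi|^2}+Q|\hat p|^2\ge\frac{|\xi\cdot(\hat v-\hat p)|^2}M\ge e^{-\kappa^2\Xi^2}\Big((1-\kappa)\frac{4\xi_1^2}M|\widehat{\one_\Omega}|^2-\frac1\kappa|\hat q|^2\Big).
\]
The last term has integral $\lesssim\kappa^{-1}(\kappa R)^{-3}\|q\|_{L^1}^2\lesssim\kappa^2\Lambda RL$. With \eqref{scaledec} we obtain $\EE[m]\ge(1-2\kappa)\gamma RL\,F_\eps[\chi]-C\kappa RL$. In particular $F_\eps[\chi]\lesssim1$, and the claim follows.
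\end{proof}

\begin{lemma}[Estimate on one scale]\label{lem-scale}
Let $\chi$ satisfy \eqref{class} and let $s\ge1$. Put
\[
\omega:=g_{\eps\sqrt s}*\chi,\qquad\eta:=\int\omega(1-\omega),\qquad b(t):=\|\omega(t)\|_s,\qquad\lambda:=2\sqrt{\pi/\max b}.
\]
Then $b\le\int\omega\,dy$ and $\int b'^2\le n_\eps[\chi](s)$. Moreover,
\begin{align}
P[\chi]&\ge\lambda\Big(\int\chi-\eta\Big)+\int_{\{b>\eta\}}W_\lambda(b)\,dt-C(s^{-1/3}+\eta^{1/2}),\label{scale1}\\
P[\chi]+\frac{n_\eps[\chi](s)}{2\pi}&\ge F_0-C(s^{-1/3}+\eta^{1/2}+\kappa).\label{scale2}
\end{align}
\end{lemma}

\begin{proof}
The first two statements follow from the definition of $\|\cdot\|_s$ and the triangle inequality. Fix $t$ and tile $\R^2$ by squares $Y$ of side $l:=s^{1/3}$. Averaging over translations of the tiling, we find one for which
\[
\sum_Y\int|\nabla_y(\omega\one_Y)|\le\int|\nabla_y\omega|+\frac4l\int\omega\,dy .
\]
Restricting the double integral for $b^2$ to $Y\times Y$ shows $\int_Y\omega^2\le\int_Y\omega\le e^{l^2/4s}b$. The sharp Sobolev inequality in the plane thus gives
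\[
\int|\nabla_y(\omega\one_Y)|\ge2\sqrt\pi\Big(\int_Y\omega^2\Big)^{1/2}\ge e^{-l^2/8s}\,2\sqrt{\pi/b}\int_Y\omega^2 .
\]
We sum over $Y$, integrate in $t$ and use $P[\omega]\le P[\chi]$. This yields
\[
P[\chi]+Cs^{-1/3}\ge\lambda\int\omega^2+\int\big(2\sqrt{\pi/b}-\lambda\big)\int\omega^2dy\,dt .
\]
Here $\int\omega^2=\int\chi-\eta$. The factor $2\sqrt{\pi/b}-\lambda$ is nonnegative, and it is at most $C\eta^{-1/2}$ on $\{b>\eta\}$. On that set we insert $\int\omega^2dy\ge b-\int\omega(1-\omega)\,dy$ and obtain \eqref{scale1}. Lemma \ref{lem-1d} and \eqref{legendre} then give \eqref{scale2}.
\end{proof}

For the largest scales we put $\bar n(\sigma):=\int\tau^2e^{-\sigma\tau^2}|\hat a_0|^2d\tau$. The kernel of $\|\cdot\|_s$ tends to $1$ boundedly as $s\to\infty$. Hence, for every $\sigma>0$,
\begin{equation}\label{outer}
n_\eps[u_\eps](\sigma/\eps^2)\to\bar n(\sigma)\qquad\text{if }u_\eps\to\chi_0\text{ in }L^1 .
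\end{equation}
The second-order term will be
\[
I[\chi]:=\int_0^\infty\big(n_0[\chi](s)-A\one_{\{s>1\}}\big)\frac{ds}s+\int_0^\infty\big(\bar n(\sigma)-A\one_{\{\sigma<1\}}\big)\frac{d\sigma}\sigma .
\]
Lemma \ref{lem-const} in the appendix shows that $I[\chi_0]=Ac_*$.

\begin{proposition}[Liminf estimate and rigidity]\label{prp-lower}
Let $\eps\to0$ and let $\chi_\eps$ satisfy \eqref{class}. Then
\[
\liminf\Lambda\,(F_\eps[\chi_\eps]-F_0)\ge\frac{\pi^2c_*}8 .
\]
If $\Lambda(F_\eps[\chi_\eps]-F_0)$ converges to this value, then $\chi_\eps\to\chi_0$ in $L^1$ after translations.
\end{proposition}

\begin{proof}
We pass to subsequences freely, and may assume $\Lambda(F_\eps[\chi_\eps]-F_0)\le C$. Write $n:=n_\eps[\chi_\eps]$ and $G(s):=2\pi(P[\chi_\eps]-F_0)+n(s)$. Since $\int_1^{\eps^{-2}}ds/s=2\Lambda$,
\begin{equation}\label{three}
4\pi\Lambda\,(F_\eps[\chi_\eps]-F_0)=\int_{\kappa^2}^1n\,\frac{ds}s+\int_1^{\eps^{-2}}G\,\frac{ds}s+\int_{\eps^{-2}}^\infty n\,\frac{ds}s .
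\end{equation}

\emph{Step 1: The small scales have bounded energy.} Let $J:=1+\int_{\kappa^2}^1n\,ds/s$. For $2\le K\le1/\kappa$ we have
\begin{equation}\label{freq}
\int_{\{\Xi>K\}}|\hat\chi_\eps|^2\lesssim\frac1K,\qquad\int_{\{\Xi\le K\}}\tau^2|\hat\chi_\eps|^2\lesssim K^2J .
\end{equation}
Indeed, \eqref{class} gives $\|\chi_\eps(\cdot+(\eps z_1,z'))-\chi_\eps\|_{L^2}^2\lesssim|z|$, and averaging over $|z|\le1/K$ yields the first bound. The second follows by restricting the integral in $J$ to $K^{-2}\le s\le2K^{-2}$.

The quantity $\eta$ of Lemma \ref{lem-scale} equals $\int(1-e^{-\eps^2s\tau^2})|\hat\chi_\eps|^2$. So $\eta\lesssim K^{-1}+\eps^2sK^2J$, and also $\eta\lesssim1$. Optimizing in $K$ gives $\eta\lesssim\kappa+\min\{1,(\eps^2sJ)^{1/3}\}$. By \eqref{scale2},
\begin{equation}\label{Glower}
G(s)\ge-C\big(s^{-1/3}+\kappa^{1/2}+\min\{1,(\eps^2sJ)^{1/6}\}\big).
\end{equation}
Inserting this into \eqref{three} gives $J\le C+C\ln J$. Hence $J\lesssim1$.

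\emph{Step 2: The cross-sections.} By \eqref{three} and \eqref{Glower} there is $s\in[\eps^{-1/2},\eps^{-1}]$ with $G(s)\le C/\Lambda$. We apply Lemma \ref{lem-scale} at this scale. Then $\eta\to0$, and by \eqref{scale1}
\[
F_0+o(1)\ge P[\chi_\eps]+\int\frac{b_\eps'^2}{2\pi}\ge\lambda(V_0-o(1))+\int_{\{b_\eps>\eta\}}W_\lambda(b_\eps)+\int\frac{b_\eps'^2}{2\pi}-o(1).
\]
Lemma \ref{lem-1d} and \eqref{legendre} imply $\lambda\to2$. Translate so that $b_\eps$ is maximal at $t=0$. Then $b_\eps$ converges weakly in $H^1$ and locally uniformly to some $b$ with $b(0)=\max b=\pi$ and $\int b\le V_0$. By lower semicontinuity, $b$ gives equality in Lemma \ref{lem-1d}. So $b=a_0$, and $\limsup P[\chi_\eps]\le F_0-A/2\pi=P_0$.

Since $\int\omega_\eps\,dy\ge b_\eps$ and $\int\omega_\eps\to\int a_0$, we have $\int\omega_\eps\,dy\to a_0$ in $L^1(\R)$. Moreover $\|\omega_\eps-\chi_\eps\|_{L^1}=2\int\chi_\eps(1-\omega_\eps)\le2\eta$ by Plancherel. Thus $a_\eps:=\int\chi_\eps\,dy\to a_0$ in $L^1(\R)$, and we may assume convergence a.e. By Fatou's lemma, $\liminf\int2\sqrt{\pi a_\eps}\ge P_0$. So the isoperimetric deficits of the slices $\chi_\eps(t)$ tend to zero in $L^1(\R)$, and along a subsequence for a.e.\ $t$. By the stability of the isoperimetric inequality \cite{FMP}, for a.e.\ $t$ the $L^1$ distance of $\chi_\eps(t)$ from the discs of area $a_0(t)$ tends to zero.

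\emph{Step 3: Compactness.} By \eqref{freq}, the integral of $|\hat\chi_\eps|^2$ over $\{|k|>K\}\cup\{|\tau|>K^2\}$ is $O(1/K)$. So all translates of $\chi_\eps$ are precompact in $L^1_{\rm loc}$. Also $\|\zeta*\chi_\eps\|_{L^2}^2\ge V_0/2$ for a fixed mollifier $\zeta$, and hence $\zeta*\chi_\eps\ge\frac13$ at some point. Its $t$-coordinate stays bounded because $a_\eps$ converges in $L^1$. After translations in $y$, we therefore have $\chi_\eps\to\chi\ne0$ in $L^1_{\rm loc}$.

By Step 2, almost every slice of $\chi$ is empty or a disc of area $a_0(t)$. By weak convergence in $L^2$,
\begin{equation}\label{inner}
n_0[\chi](s)\le\liminf n_\eps[\chi_\eps](s)\qquad\text{for all }s>0 .
\end{equation}
By Step 1 this is finite for some $s<1$. So $t\mapsto\|\chi(t)\|_s$ has a continuous representative. On $(-\frac\pi2,\frac\pi2)$ it equals either $0$ or the positive continuous function $\|\chi_0(t)\|_s$. As $\chi\neq0$, it never vanishes there. Thus $\chi(t,y)=\chi_0(t,y-y_0(t))$ for some measurable $y_0$. No mass is lost, and $\chi_\eps\to\chi$ in $L^1$.

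\emph{Step 4: The axis is straight.} Since $P[\chi_\eps]\to P_0$, we have $G=n-A+o(1)$. The limit \eqref{outer} depends only on the areas of the slices, so it also holds for $\chi_\eps$. We split the middle integral in \eqref{three} at $s=1/\eps$ and substitute $\sigma=\eps^2s$ for $s>1/\eps$. Fatou's lemma applies by \eqref{Glower}, because $\kappa^{1/2}\Lambda\to0$. With \eqref{inner} we get
\[
\liminf4\pi\Lambda\,(F_\eps[\chi_\eps]-F_0)\ge I[\chi].
\]
Let $\psi$ and $\psi_0$ be the Fourier transforms of $\chi$ and $\chi_0$ in $y$. Then $\psi_0$ is real, $\psi=e^{-ik\cdot y_0(t)}\psi_0$, and $\psi(\cdot,k)\in H^1(\R)$ for a.e.\ $k$. Hence
\[
|\partial_t\psi|\ge\big|\partial_t|\psi|\big|=|\partial_t\psi_0|,
\]
and so $I[\chi]\ge I[\chi_0]=Ac_*$. This is the asserted bound. For $|k|<1$ and $|t|<\frac\pi2$ we have $\psi_0>0$. Equality therefore forces $e^{-ik\cdot y_0(t)}$ to be independent of $t$ for a.e.\ such $k$, and then $y_0$ is constant.
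\end{proof}

\begin{proposition}[Upper bound]\label{prp-upper}
As $h\to0$,
\[
\BB(h)\le\frac{\pi^2}2\gamma RL\Big(1+\frac{c_*+o(1)}{4\Lambda}\Big).
\]
\end{proposition}

\begin{proof}
\emph{The wall.} Restrict the Bloch profile $2\arctan e^{\sqrt Q(d-1/(2\kappa))}$ to $0\le d\le1/\kappa$, stretch its range affinely to $[0,\pi]$, and extend it by constants. The resulting nondecreasing function $\vartheta$ satisfies
\[
\int\vartheta'^2\le\frac\gamma2+\kappa,\qquad Q\int\sin^2\vartheta\le\frac\gamma2+\kappa,\qquad\|\vartheta'\|_{L^\infty}+\int\sin\vartheta\lesssim1 .
\]
Let $r(x_1):=R\rho(x_1/L)$ and $d:=r(x_1)-|x'|$. Note that $\int rr'^2\lesssim R^3/L\lesssim L$. Put
\[
\bar m:=\Big(-\cos\vartheta(d),\ \sin\vartheta(d)\frac{(-x_3,x_2)}{\max\{1,|x'|\}}\Big),
\]
and define $u=u(t,y)$ by $2u^\sharp=1+\bar m_1$. The field $(0,\bar m')$ is divergence free, and $\|u-\chi_0\|_{L^1}\lesssim\kappa$. For $|x'|>1$,
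\[
|\nabla\bar m|^2=\vartheta'(d)^2(1+r'^2)+|x'|^{-2}\sin^2\vartheta(d).
\]
The set $\{|x'|<\min\{1,r\}\}$ contains $\{|\bar m|<1\}$. Its volume and its exchange energy are $O(L)$. Lemma \ref{lem-proj} thus gives $m^0\in\AA$ with $\|m^0-\bar m\|_{L^1}\lesssim L$, $\|(m^0)'\|_{L^1}\lesssim RL$ and
\begin{equation}\label{wall}
\max\Big\{D[m^0],\ Q\int|(m^0)'|^2\Big\}\le\gamma RL\Big(\frac{P_0}2+C\kappa\Big).
\end{equation}

\emph{The stray field.} For each $t$, the derivative $\partial_tu(t)$ is $\rho'(t)$ times an average of arclength measures on circles with radii in $[(\rho(t)-1/(\kappa R))_+,\rho(t)]$. For a circle of radius $\varrho$, the square of the norm $\|\cdot\|_s$ is at most $\min\{(2\pi\varrho)^2,C\varrho\sqrt s\}$. Therefore
\[
n_\eps[u](s)\le n_0[u](s)\le\min\{A,C\sqrt s\},\qquad n_0[u](s)\to n_0[\chi_0](s).
\]
Also $n_\eps[u](\sigma/\eps^2)\le\|u\|_{L^1}^2\|g_{\sqrt\sigma}'\|_{L^2}^2\lesssim\sigma^{-3/2}$. We split the scales as in Step 4 above. By \eqref{outer} and the reverse Fatou lemma,
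\begin{equation}\label{nupper}
\int_0^\infty n_\eps[u]\frac{ds}s\le2\Lambda A+I[\chi_0]+o(1).
\end{equation}

\emph{The tilt.} Define the transverse field $p$ by
\[
\hat p:=-\frac{2\xi_1\widehat{u^\sharp}}{QM}\,(0,\xi')\,\one_{\{\kappa\Xi<1\}} .
\]
On $\{\kappa\Xi<1\}$, the Fourier integrand of $\int|H[2u^\sharp e_1+p]|^2+Q|p|^2$ equals $4\xi_1^2|\widehat{u^\sharp}|^2/M$. Elsewhere it is at most $C(1-e^{-\kappa^2\Xi^2})$ times this expression. Since $\int_0^{\kappa^2}n_\eps[u]\,ds/s\lesssim\kappa$, we get from \eqref{scaledec} and \eqref{nupper}
\begin{equation}\label{field}
\int|H[\bar m+e_1+p]|^2+Q|p|^2\le\frac{\pi^2}4\gamma RL\Big(1+\frac{c_*+o(1)}{2\Lambda}\Big).
\end{equation}
The field $p$ has frequencies $|\xi|\lesssim(\kappa R)^{-1}$ and $\|p\|_{L^2}^2\lesssim RL$. By \eqref{relations}, $\|p\|_{L^\infty}\lesssim\kappa$ and $\|\nabla p\|_{L^2}^2\lesssim\kappa^2RL$.

Let $m:=(m^0+p)/|m^0+p|$. Then
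\[
|\nabla m|\le(1+C\kappa)(|\nabla m^0|+|\nabla p|),\qquad|m-m^0-p|\lesssim|p||(m^0)'|+|p|^2 .
\]
The last expression has $L^1$ norm $O(RL)$ and squared $L^2$ norm $O(\kappa^2RL)$. The mixed term in the anisotropy is bounded by $C\int|p||(m^0)'|\lesssim\kappa RL$. Since $p_1=0$, we have $4hV[m]=\gamma RL(2V_0+O(\kappa))$. Together with \eqref{values}, \eqref{wall} and \eqref{field}, this shows
\[
D[m]\le\frac{3\pi^2}4\gamma RL(1+C\kappa),\qquad U[m]\ge\frac{\pi^2}4\gamma RL\Big(1-\frac{c_*+o(1)}{2\Lambda}\Big).
\]
The claim follows from \eqref{upperB}.
\end{proof}

We can now conclude. Recall that $F_0-2V_0=\pi^2/2$. By Lemma \ref{lem-reduce} and Proposition \ref{prp-lower},
\begin{equation}\label{final}
\BB(h)\ge\inf_{V[m]=V_0R^2L}\EE_h[m]\ge\frac{\pi^2}2\gamma RL\Big(1+\frac{c_*+o(1)}{4\Lambda}\Big),
\end{equation}
which matches Proposition \ref{prp-upper}. Part (1) follows, because
\[
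\frac{\pi^2}2\gamma RL=\frac{8\pi^2Q^2}{\sqrt{1+Q}}h^{-5/2}\sqrt{2\Lambda},\qquad2\Lambda=\ln\frac1h+\ln\ln\frac1h+o(1).
\]
Under \eqref{almost}, the sets from Lemma \ref{lem-reduce} attain the bound in Proposition \ref{prp-lower}. This gives part (2) in that case. For critical nuclei choose $s_h$ with $s_h^3V[m_h]=V_0R^2L$. By \eqref{dilation}, the dilations $m_h(\cdot/s_h)$ satisfy \eqref{almost}. By \eqref{final}, $3s_h-s_h^3\to2$, so $s_h\to1$. Hence part (2) holds for $m_h$ as well. \qed

\subsection{Proof of Theorem \ref{thm-tree}}

For critical nuclei choose $s_h$ with $s_h^3V[m_h]=c_1h^{-7/2}$. By \eqref{dilation}, \eqref{lowerB} and Theorem \ref{thm-scaling}, we have $3s_h-s_h^3\gtrsim1$, so $s_h\sim1$. Thus $V[m_h]\sim h^{-7/2}$ and $\EE[m_h]=\BB(h)+4hV[m_h]\lesssim h^{-5/2}$. From now on we use only these two bounds.

Let $R:=1/h$ and $L:=R^{3/2}$, and let $f_h,g_h,\alpha_h,\nu_h$ be as in Lemma \ref{lem-local}. Then $\alpha_h(\R^3)\sim1$ and $\nu_h(\R^3)\lesssim1$.

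\emph{The limit is not zero.} Suppose that, along a subsequence, the supremum of $\alpha_h$ over unit cubes tends to zero. For fixed $l$ and small $h$, Lemma \ref{lem-local} then applies with $\beta=2\sqrt l$ to all cubes of side $l$. Summing over a tiling gives $1\lesssim l^{1/4}$, which is false for small $l$. After translations and along a subsequence we therefore have weak-$*$ limits $\alpha_h\to\alpha\ne0$ and $\nu_h\to\nu$.

The measures $h^{-1}f_h(L\cdot)\,dx=v_h(L\cdot)\,\alpha_h$ converge to some $T$ with $2w_0\alpha\le T_1$ and $|T|\le2\alpha$. The fields $h^{-1}(v_h-f_h)(L\cdot)$ and $h^{-1}g_h(L\cdot)$ are bounded in $L^2$, with weak limits $p$ and $g$. This proves the asserted convergence, and $\DIV(T+g)=0$.

\emph{The limit is one-dimensional.} Let $x$ be a point with $\alpha(B_r(x))=o(r)$ as $r\to0$. Fix $\beta>0$. For small $r$ we can pass to the limit $h\to0$ in Lemma \ref{lem-local}, for the cube of side $2r$ centred at $x$. We obtain
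\[
\alpha(B_r(x))\lesssim(\sqrt\beta+r^2/\beta)\,\nu(B_{6r}(x)).
\]
As $\beta$ is arbitrary, $\alpha(B_r(x))=o(\nu(B_{6r}(x)))$. By the Besicovitch differentiation theorem, for $\alpha$-a.e.\ $x$ both $\nu(B_r(x))$ and $r^3$ are $O(\alpha(B_r(x)))$. At such a point the first bound would give $\alpha(B_r(x))=o(\alpha(B_{6r}(x)))$. Then $\alpha(B_r(x))=o(r^3)$, contradicting the second bound. So $\alpha$ has positive upper $1$-density $\alpha$-a.e. Hence it is concentrated on a set $\Gamma_0$ of $\sigma$-finite length.

By Smirnov's theorem \cite{Smi}, a finite vector measure whose divergence is a finite measure is a superposition of oriented rectifiable curves, without cancellation. We apply this to $\zeta(T+g)$ for cutoff functions $\zeta$. Its restriction to $\Gamma_0$ is $\zeta T$. Therefore $T$ vanishes on $\HH^1$-null sets and on the purely unrectifiable part of $\Gamma_0$, and it is tangent to the rectifiable part $\Gamma$. This proves (1).

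\emph{The charge.} We have $\DIV T=-\DIV g\in\dot H^{-1}$. If this were zero, testing with $x_1\zeta(x/r)$ and letting $r\to\infty$ would give $T_1(\R^3)=0$, which is false. Finally, a compact set which supports a nonzero element of $H^{-1}$ has positive Newtonian capacity. Subsets of $\R^3$ of $\sigma$-finite length have capacity zero \cite[Sec.~4.7]{EG}. Applying this to the localizations $\zeta\DIV T$ proves (2). \qed

\appendix
\section{}

It remains to evaluate the second-order term for the cycloid.

\begin{lemma}\label{lem-const}
The integrals defining $I[\chi_0]$ converge absolutely, and $I[\chi_0]=Ac_*$.
\end{lemma}

\begin{proof}
For $z>0$ we have
\[
\int_0^\infty\big(e^{-\sigma z}-\one_{\{\sigma<1\}}\big)\frac{d\sigma}\sigma=-\ln z-\gamma_E,
\]
and the integral of the absolute value is $O(1+|\ln z|)$. The function $a_0'$ has compact support and bounded variation, so $|\widehat{a_0'}|\lesssim(1+|\tau|)^{-1}$. With $z=\tau^2$, the second integral in $I[\chi_0]$ equals $-\int|\widehat{a_0'}|^2(\ln\tau^2+\gamma_E)\,d\tau$.

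Next, $\partial_t\chi_0(t)$ is $a_0'(t)$ times the uniform probability measure on the circle of radius $\rho(t)$. The mean of $\ln|y-\tilde y|$ over pairs of points on this circle is $\ln\rho(t)$. With $\sigma=1/s$ and $z=|y-\tilde y|^2/4$, the first integral in $I[\chi_0]$ equals $\int a_0'^2(\ln(4/\rho^2)-\gamma_E)\,dt$. By \eqref{cstar}, the sum of the two is $Ac_*$.
\end{proof}

\end{document}
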